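\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{fullpage}

\newcommand\R{{\mathbb R}}
\newcommand\C{{\mathbb C}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\diag}{diag}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{equation}{section}

\begin{document}
\title{Polynomial stability bounds for the 1-d cubic NLS equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study how fast two solutions of the cubic Nonlinear Schr\"odinger
equation on the line can separate. For the defocusing equation we prove that
the Lipschitz constant of the time $t$ flow on the unit ball of $L^2$ grows
polynomially. For the focusing equation its logarithm is comparable to
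$t^{1/3}$. This answers a question of Koch and Tataru. The two signs differ
below $L^2$ as well. On bounded subsets of $H^s$, $-\frac12<s<0$, the
defocusing flow is H\"older continuous in every weaker subcritical Sobolev
norm, while the modulus of continuity of the focusing flow is logarithmic.
The proofs reduce the linearized flow to the integral of an entire function,
which we estimate along a level curve determined by the solution.
\end{abstract}
\maketitle

\section{Introduction}

This article is about the cubic Nonlinear Schr\"odinger equation (NLS)
\begin{equation}\label{nls}
iu_t+u_{xx}=2\nu|u|^2u,\qquad u(0)=u_0,
\end{equation}
on the real line. The sign $\nu=1$ is defocusing and $\nu=-1$ is focusing.
The set of solutions is preserved by time reversal
$u(t,x)\to\bar u(-t,x)$, and by the scaling and Galilean symmetries
\[
u(t,x)\to\mu u(\mu^2t,\mu x),\qquad
u(t,x)\to e^{i(kx-k^2t)}u(t,x-2kt).
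\]
The scale invariant Sobolev exponent is $-\frac12$.

For data in $L^2$ there is a global flow which conserves the $L^2$ norm
\cite{Ts}. Let $L(t)$ be the best constant in the inequality
\begin{equation}\label{lip}
\|u(t)-v(t)\|_{L^2}\le L(t)\|u_0-v_0\|_{L^2},\qquad
\|u_0\|_{L^2},\ \|v_0\|_{L^2}\le1,
\end{equation}
for pairs of solutions. By scaling, the best constant for data with
$\|u_0\|_{L^2}^2,\|v_0\|^2_{L^2}\le\mu$ is $L(\mu^2t)$. Thus one function
describes both long times and large data. It is even, and nondecreasing for
$t\geq0$. Iterating the local theory gives $L(t)\lesssim e^{C|t|}$.

In the introduction to \cite{KT12}, Koch and Tataru raise two problems. One
is to replace this exponential by a polynomial. The other is to prove
continuous dependence on the data in negative Sobolev spaces, where uniform
continuity is known to fail \cite{KPV,CCT03}. They suggest that the two are
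closely related, and that the sign of the nonlinearity may matter in both.

There has been much progress on the second problem. The a-priori bounds of
\cite{CCT08,KT07,KT12} were extended to all $s>-\frac12$ by
Koch-Tataru~\cite{KT18} and Killip-Vi\c san-Zhang~\cite{KVZ}. Then
Harrop-Griffiths, Killip and Vi\c san \cite{HKV} proved that the flow on
Schwartz functions extends continuously to $H^s$ for every $s>-\frac12$.
Their theorem is the same for both signs. It is obtained by a compactness
argument, and does not give a modulus of continuity.

To our knowledge the first problem has remained open. Long time information
is available for localized data by inverse scattering \cite{DZ}, and near
multisolitons \cite{KTm}. On the circle one has Birkhoff coordinates in the
defocusing case \cite{GK}; see \cite{FW} for a recent application to the
growth of numerical errors. For general data on the line, the closest results
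are the global space-time bounds for the defocusing equation due to
Ifrim-Tataru~\cite{IT} in $L^2$ and to Ifrim-Martinez-Tataru~\cite{IMT} in
$H^s$. Inserted in Gronwall's inequality, the bounds of \cite{IT} give a
stretched exponential in \eqref{lip}, but not a polynomial.

Our main result solves the first problem for both signs.

\begin{theorem}\label{t:lip}
There are constants $c,C>0$ such that the following holds for $t\ge1$.

a) In the defocusing case
\[
c\,t^{\frac13}\le L(t)\le C\,t^{\frac{17}4}.
\]

b) In the focusing case
\[
c\exp(c\,t^{\frac13})\le L(t)\le C\exp(C\,t^{\frac13}).
\]
\end{theorem}

In particular any two $L^2$ solutions of the defocusing equation satisfy
\[
\|u(t)-v(t)\|_{L^2}\lesssim
\big(1+|t|(\|u_0\|_{L^2}+\|v_0\|_{L^2})^4\big)^{\frac{17}4}
\|u_0-v_0\|_{L^2},
\]
and no bound of this kind is true for the focusing equation. We do not
determine the best power in part a), and do not expect it to be
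$\frac{17}4$.

As a consequence, the defocusing flow describes its small perturbations,
integrable or not, over times which are polynomial rather than logarithmic
in the size of the perturbation.

\begin{cor}\label{c:forced}
Let $v\in C([0,t];L^2)\cap L^4([0,t];L^\infty)$ solve
$iv_t+v_{xx}=2|v|^2v+g$, with $\|v\|_{L^\infty L^2}\le1$. If $u$ solves the
defocusing equation \eqref{nls} with $u(0)=v(0)$, then
\[
\|u(t)-v(t)\|_{L^2}\lesssim(1+t)^{\frac{17}4}\|g\|_{L^1([0,t];L^2)}.
\]
\end{cor}

The same method gives a quantitative answer to the second problem in the
whole subcritical range. Here too the answer depends on the sign.

\begin{theorem}\label{t:holder}
Let $-\frac12<s_0<s<0$ and $R_0>0$. There are $\gamma=\gamma(s,s_0)>0$ and
$C=C(s,s_0,R_0)$ with the following properties. Let $u$ and $v$ solve
\eqref{nls}, with
\[
\|u_0\|_{H^s},\ \|v_0\|_{H^s}\le R_0,\qquad d=\|u_0-v_0\|_{H^{s_0}}.
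\]

a) In the defocusing case
\[
\|u(t)-v(t)\|_{H^{s_0}}\le C(1+|t|)\,d^{\gamma}.
\]

b) In the focusing case
\[
\|u(t)-v(t)\|_{H^{s_0}}\le C(1+|t|)\big(\log(2+d^{-1})\big)^{-\gamma}.
\]
Moreover, there are $\gamma'<\infty$ and a sequence of such pairs, with
$d\to0$, for which
\[
\|u(1)-v(1)\|_{H^{s_0}}\ge(\log d^{-1})^{-\gamma'}.
\]
\end{theorem}

One cannot take $s_0=s$, by \cite{KPV,CCT03}. Solutions with $H^s$ data are
understood as limits of Schwartz solutions, as in \cite{HKV}. We prove the
upper bounds for Schwartz solutions without using the theorem of \cite{HKV},
so they also show directly that these limits exist.

\subsection{Some heuristics}
Consider data of unit mass spread evenly over an interval of length
$\ell\gg1$. The amplitude and the speed of sound are of order $\ell^{-1/2}$,
so this plateau survives for a time $t\sim\ell^{3/2}$. During that time the
linearized equation
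\begin{equation}\label{lin}
iw_t+w_{xx}=2\nu(2|u|^2w+u^2\bar w)
\end{equation}
has coefficients of size $\ell^{-1}$, and their integral in time is
$t^{1/3}$. In the focusing case the plateau is modulationally unstable, and
one expects an amplification by $\exp(ct^{1/3})$. In the defocusing case the
coefficients are equally large. Hence a polynomial bound cannot come from
an argument which uses only their size.

It is also not enough to conjugate the flow by the scattering transform. For
the plateau the transmission coefficient is exponentially small or large in
$\ell^{1/2}$, and the standard bounds for the inverse problem lose a
corresponding factor for either sign. What distinguishes the defocusing
equation is that its Lax operator is self-adjoint. Its Green's function
therefore grows only polynomially near the real axis, even when the Jost
solutions are exponentially large. We will choose a contour on which the
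Green's function is all that matters.

\subsection{An outline of the proof}
The upper bounds in Theorem~\ref{t:lip} come from a pointwise estimate for
the linearized flow.

\begin{proposition}\label{p:disp}
Let $u$ be a Schwartz solution of \eqref{nls} with $\|u_0\|_{L^2}\le1$, and
let $w$ solve \eqref{lin} with data $w_0\in L^1\cap L^2$. Then for $t>0$
\[
\|w(t)\|_{L^\infty}\lesssim(t^{-\frac12}+K(t))\|w_0\|_{L^1},\qquad
K(t)=\begin{cases}(1+t)^3,&\nu=1,\\ \exp(Ct^{\frac13}),&\nu=-1.\end{cases}
\]
\end{proposition}

To prove it we consider the transfer matrix $T(z)$ of the Lax pair between
the points $(0,y)$ and $(t,x)$. This is an entire function of the spectral
parameter. Up to harmless errors, the kernel of the linearized flow is the
integral of the square of an entry of $T$ between two complex conjugate
points, and we are free to choose the path. In the focusing case we use a
straight segment. In the defocusing case $|T|$ is bounded by the Green's
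function times $e^{|h|}$, where $h$ is harmonic in the upper half-plane. We
follow a level curve of $h$ almost down to the real axis, and cross the axis
by means of Beurling's estimate.

Both focusing lower bounds come from one example.

\begin{proposition}\label{p:pair}
Let $\nu=-1$. For each integer $N\ge1$ there are solutions $v$ and $\tilde v$
of \eqref{nls}, of mass at most $8N$ and with $H^1$ norms
$O(N^{3/2})$ at all times, such that
\[
\|v(0)-\tilde v(0)\|_{L^2}\gtrsim N^{-\frac12},\qquad
\|v(N/7)-\tilde v(N/7)\|_{L^2}\lesssim e^{-cN}.
\]
\end{proposition}

Below $L^2$ we compare the NLS flow with flows $\Phi^\kappa_t$ whose
dispersion relation is flattened at frequencies above $\kappa$.

\begin{proposition}\label{p:reg}
Let $-\frac12<s_0<s<0$. There are $\varepsilon,\beta>0$ such that the
following holds for $t\ge0$ and for Schwartz data $u_0,v_0$ of $H^s$ norm at
most $\varepsilon$.

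a) If $\Lambda$ is sufficiently large and $\kappa=\Lambda^3(1+t)$, then the
solution of \eqref{nls} satisfies
\[
\|u(t)-\Phi^\kappa_tu_0\|_{H^{s_0}}\lesssim\Lambda^{-\beta}.
\]

b) For $\kappa\ge16$ we have
\[
\|\Phi^\kappa_tu_0-\Phi^\kappa_tv_0\|_{H^{s_0}}\lesssim
\|u_0-v_0\|_{H^{s_0}}\cdot
\begin{cases}(\kappa(1+t))^C,&\nu=1,\\ \exp(C\kappa^3t),&\nu=-1.\end{cases}
\]
\end{proposition}

Several ideas are taken from earlier work. The Lax pair is that of
Zakharov-Shabat~\cite{ZS}. Our formula for the linearized flow is a form of
the expansion in squared eigenfunctions of Kaup~\cite{Kaup}, and the contour
deformations are in the spirit of Deift-Zhou~\cite{DZ}. The entire solution
of the Lax pair normalized at a space-time point is the basis of the
transform of Bilman-Miller~\cite{BM}. Proposition~\ref{p:pair} starts from a
coherent superposition of many solitons, of the kind studied in
\cite{BB,BLM}. The flows $\Phi^\kappa_t$ are those of \cite{HKV}, and the
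idea of comparing with such flows is due to Killip-Vi\c san~\cite{KV}. Our
comparison argument is different, and uses no local smoothing estimates.

Section~\ref{s:T} introduces the transfer matrix. Proposition~\ref{p:disp}
is proved in Sections~\ref{s:lin} and \ref{s:contour}. The examples are in
Section~\ref{s:lower}, and Proposition~\ref{p:reg} is proved in
Section~\ref{s:reg}. The last section derives the theorems.

\section{The transfer matrix}\label{s:T}

We write $z=\lambda+i\eta$, and use $|\cdot|$ for the Euclidean norm of
vectors and matrices. Set
\[
\sigma_3=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\quad
U=\begin{pmatrix}0&u\\ \nu\bar u&0\end{pmatrix},\quad
J=\begin{pmatrix}0&1\\ \nu&0\end{pmatrix},\quad
A(z)=-iz\sigma_3+U.
\]
For a matrix function $X$ let $X^\sharp(z)=J\overline{X(\bar z)}J^{-1}$.
This operation respects products, and $|X^\sharp(z)|=|X(\bar z)|$. We have
$X^\sharp_{12}(z)=\nu\overline{X_{21}(\bar z)}$ and $A^\sharp=A$.

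Let $u\in L^2$ and $\eta>0$. The Jost solutions of $\psi_x=A\psi$ are
$e^{-izx}m_-$ and $e^{izx}m_+$, where $m_-=(a_-,b_-)^t$ and
$m_+=(b_+,a_+)^t$ are the bounded solutions of
\begin{equation}\label{volterra}
\begin{aligned}
a_-(x)&=1+\int_{-\infty}^xub_-\,dy,&
b_-(x)&=\nu\int_{-\infty}^xe^{2iz(x-y)}\bar ua_-\,dy,\\
a_+(x)&=1-\nu\int_x^\infty\bar ub_+\,dy,&
b_+(x)&=-\int_x^\infty e^{2iz(y-x)}ua_+\,dy.
\end{aligned}
\end{equation}
These Volterra equations are solved by iteration. The solutions are unique,
holomorphic in $z$, and smooth functions of $u\in L^2$ with values in
$L^\infty$. By Young's and Gronwall's inequalities,
\begin{equation}\label{jost}
|a_\pm-1|\le e^{\|u\|_{L^2}^2/2\eta}-1,\qquad
|b_\pm(x)|\le e^{\|u\|_{L^2}^2/2\eta}\int_0^\infty e^{-2\eta y}|u(x\pm y)|\,dy.
\end{equation}
In particular $b_\pm\to0$ as $|x|\to\infty$. Let $M$ be the matrix with
columns $m_-,m_+$. Its determinant $a(z)$ is independent of $x$, and equals
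$a_-(+\infty)=a_+(-\infty)$. It is the reciprocal of the transmission
coefficient.

The sign of the equation enters through the identity
\[
\partial_x(|a_\pm|^2-\nu|b_\pm|^2)=\mp4\nu\eta|b_\pm|^2.
\]
It gives
\begin{equation}\label{bl2}
4\eta\|b_\pm\|_{L^2}^2=\nu(|a|^2-1),
\end{equation}
as well as
\begin{align}
&|m_\pm|\le1,\quad |m_-|\text{ is nonincreasing in }x,\quad
|m_+|\text{ is nondecreasing in }x&&(\nu=-1),\label{foc}\\
&1\le|a_\pm|^2-|b_\pm|^2\le|a|^2&&(\nu=1).\label{defoc}
\end{align}
For both signs $\alpha=\nu\log|a|$ is nonnegative and superharmonic in the
upper half-plane. Hence
\begin{equation}\label{poisson}
\frac1\pi\int_\R\frac{\Lambda-\eta}{\lambda^2+(\Lambda-\eta)^2}\,
\alpha(\lambda+i\eta)\,d\lambda\le\alpha(i\Lambda),\qquad0<\eta<\Lambda.
\end{equation}

Where $a\ne0$, let $\Pi=M\diag(1,0)M^{-1}$ be the projection onto $m_-$ along
$m_+$. It plays the role of the diagonal Green's function. With
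$f_\pm=b_\pm/a_\pm$ we have
\begin{equation}\label{Pi}
\Pi_x=[A,\Pi],\quad|\Pi|=\frac{|m_-||m_+|}{|a|},\quad
\Pi_{12}=\frac{-f_+}{1-f_-f_+},\quad\Pi_{21}=\frac{f_-}{1-f_-f_+}.
\end{equation}

We will use Harnack's inequalities for a nonnegative harmonic function $p$ in
the upper half-plane. They follow from its Poisson representation:
\begin{equation}\label{harnack}
|\nabla p|\le\frac p\eta,\qquad\text{and}\qquad
\frac\eta{3\Lambda}\,p(\lambda_0+i\Lambda)\le p(z)\le
\frac{3\Lambda}\eta\,p(\lambda_0+i\Lambda)
\quad\text{if }|\lambda-\lambda_0|,\,\eta\le\Lambda.
\end{equation}

\begin{lemma}\label{l:green}
Let $\nu=1$, and suppose that $|f_\pm(x,\lambda_0+i\Lambda)|\le\frac12$. Then
for $|\lambda-\lambda_0|\le\Lambda$ and $0<\eta\le\Lambda$,
\[
|\Pi(x,z)|\lesssim\Lambda/\eta,\qquad
|m_\pm(x,z)|^2\lesssim|a(z)|^2\Lambda/\eta.
\]
\end{lemma}

\begin{proof}
By \eqref{defoc} the functions $f_\pm$ are holomorphic and $|f_\pm|<1$. Apply
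\eqref{harnack} to $1-\re(\zeta f_\pm)$ for each $\zeta$ of modulus one. This
gives $1-|f_\pm|\gtrsim\eta/\Lambda$. It remains to note that
$|\Pi|\le2/|1-f_-f_+|$ and $|m_\pm|^2\le2|a|^2/(1-|f_\pm|^2)$.
\end{proof}

Now let $u$ depend on time. Equation \eqref{nls} is equivalent to
\begin{equation}\label{zc}
U_t=B_x-[A,B],
\end{equation}
with $B=-2iz^2\sigma_3+2zU+i\sigma_3(U_x-U^2)$. For Schwartz solutions
\begin{equation}\label{Bprop}
\operatorname{tr}B=0,\qquad B^\sharp=B,\qquad
B\to-i\omega(z)\sigma_3\ \text{ as }|x|\to\infty,
\end{equation}
where $\omega(z)=2z^2$. In the rest of this section and in
Lemma~\ref{l:var} we use only \eqref{zc}, \eqref{Bprop} and
$u\in C^1(\R;H^1)$. In Section~\ref{s:reg} we will apply the results to
another pair $B,\omega$, rational in $z$; the poles are then to be excluded.

By \eqref{zc} the system
\begin{equation}\label{lax}
\psi_x=A\psi,\qquad\psi_t=B\psi
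\end{equation}
is compatible. For two space-time points $P,Q$ the \emph{transfer matrix}
$T=T(P,Q;z)$ is defined by requiring that $\psi(P)=T\psi(Q)$ for all
solutions of \eqref{lax}. It satisfies $\det T=1$ and $T^\sharp=T$. It is
holomorphic in $z$ wherever $B$ is, so for NLS it is entire.

\begin{lemma}\label{l:T}
The functions $\psi_\pm=e^{\pm i(xz+t\omega(z))}m_\pm$ solve \eqref{lax}, and
$a$ is conserved. Let $P=(t,x)$, $Q=(0,y)$ and
$\theta=(x-y)z+t\omega(z)$. If $\eta>0$ and $a(z)\ne0$, then
\begin{equation}\label{TM}
T=M(P)e^{-i\theta\sigma_3}M(Q)^{-1}=G^-+G^+,
\end{equation}
where
\begin{equation}\label{G}
\begin{split}
G^-&=T\,\Pi(Q)=a^{-1}e^{-i\theta}\,m_-(P)\,(a_+,-b_+)(Q),\\
G^+&=T(I-\Pi(Q))=a^{-1}e^{i\theta}\,m_+(P)\,(-b_-,a_-)(Q).
\end{split}
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{zc}, $(\partial_t-B)\psi_-$ solves the first equation in
\eqref{lax}. After multiplication by $e^{i(xz+t\omega)}$ it becomes
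$\partial_tm_--i\omega m_--Bm_-$, which tends to zero as $x\to-\infty$. By
uniqueness for the Volterra equations it vanishes. The same argument applies
to $\psi_+$. Since $B$ has trace zero, $a=\det(\psi_-,\psi_+)$ is constant,
and the formulas follow.
\end{proof}

We extend $\Pi$ and $G^\pm$ to the lower half-plane by the rule $X=X^\sharp$,
and set $\alpha(\bar z)=\alpha(z)$. The relations $G^-=T\Pi(Q)$ and
$T=G^-+G^+$ remain valid there.

Formula \eqref{G} leads to two bounds for $T$. The first holds for both
signs:
\begin{equation}\label{Tcrude}
|T|\le2e^{|\im\theta|}|a|^{-1}\max_{\pm,\,P,\,Q}|m_\pm|^2,\qquad\eta>0.
\end{equation}
The second is specific to $\nu=1$. In that case
\[
p_1=\log|a_-(P)|,\qquad p_0=\log|a_-(Q)|
\]
are nonnegative harmonic functions of $z$ in the upper half-plane, and
$|a_-|\le|m_-|\le\sqrt2|a_-|$. Comparing \eqref{G} with \eqref{Pi} we obtain
\begin{equation}\label{Th}
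|G^-|\lesssim|\Pi(Q)|e^{h},\qquad|G^+|\lesssim|\Pi(P)|e^{-h},\qquad
h:=\im\theta+p_1-p_0.
\end{equation}
Thus, wherever the harmonic function $h$ is bounded, $T$ is controlled by
$\Pi$ alone.

\section{The linearized equation}\label{s:lin}

Let $w_0\in C_0^\infty$, and consider the solutions with data $u_0+\tau w_0$,
$\tau\in\R$. A dot denotes the derivative in $\tau$ at $\tau=0$, so that
$w=\dot u$ solves the linearized equation. Fix $P=(t,x)$ and let
$\Omega=\dot M(P)M(P)^{-1}$, extended to $\eta<0$ by $\Omega=\Omega^\sharp$.

\begin{lemma}\label{l:var}
Let $y_+$ lie to the right of the support of $w_0$. Put $T_+=T(P,(0,y_+))$
and $E=\dot T_+T_+^{-1}$. Then, with $T$ and $G^+$ taken between $Q=(0,y)$
and $P$,
\begin{equation}\label{var}
\Omega_{12}=E_{12}+\int\big(T_{11}G^+_{11}\,w_0(y)
-\nu T_{12}G^+_{12}\,\bar w_0(y)\big)\,dy.
\end{equation}
\end{lemma}

\begin{proof}
Let $\eta>0$. Choose $y_-$ to the left of the support, and define $T_-$ and
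$E_-=\dot T_-T_-^{-1}$ in the same way. The vectors $\psi_\pm(0,y_\pm)$ do
not depend on $\tau$, and $\psi_\pm(P)=T_\pm\psi_\pm(0,y_\pm)$. Hence
$\dot m_+=Em_+$ and $\dot m_-=E_-m_-$ at $P$. In other words
\[
\Omega=E+(E_--E)\Pi(P).
\]
We have $T_-=T_+T((0,y_+),(0,y_-))$. Differentiating the last factor by
Duhamel's formula gives
\[
E_--E=\int T\,\dot U(0,y)\,T^{-1}\,dy.
\]
Finally $T^{-1}\Pi(P)=\Pi(Q)T^{-1}=\adj G^+$, where $\adj$ is the adjugate
matrix. Thus
\[
\Omega=E+\int T\,\dot U(0,y)\adj G^+\,dy.
\]
This identity extends to $\eta<0$ by symmetry, and \eqref{var} is its $(1,2)$
entry.
\end{proof}

For $j=1$ or $j=2$ we abbreviate
\[
F=T_{1j}^2,\qquad X^\pm=(G^\pm_{1j})^2,\qquad Z=G^-_{1j}G^+_{1j}.
\]
The integrands in \eqref{var} can then be written in two ways,
\begin{equation}\label{two}
T_{1j}G^+_{1j}=X^++Z=F-X^--Z.
\end{equation}
In each product $G^-_{ij}G^+_{ij}$ the exponentials cancel, and there is one
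factor $b_\pm$ at each of the two points. So wherever $M(P)$, $M(Q)$ and
$a^{-1}$ are bounded,
\begin{equation}\label{Z}
|Z(z)|+|Z(\bar z)|\lesssim\max_\pm|b_\pm(P,z)|\,\max_\pm|b_\pm(Q,z)|.
\end{equation}

We now specialize to NLS, with $t>0$. Then
\[
\im\theta=4t(\lambda-\xi)\eta,\qquad\xi=\frac{y-x}{4t}.
\]

\begin{lemma}\label{l:kernel}
Let $u$ be a Schwartz solution of \eqref{nls} with $\|u_0\|_{L^2}\le1$. Then
\[
|w(t,x)|\lesssim\int\Big(1+t^{-\frac12}+\sum_{j=1,2}
\Big|\int_{\xi-2i}^{\xi+2i}T_{1j}(z)^2\,dz\Big|\Big)|w_0(y)|\,dy.
\]
\end{lemma}

\begin{proof}
Since $u(t)$ and $w(t)$ are Schwartz functions, $M$ and $\dot M$ are bounded
and continuous up to the real axis. Integrating by parts in \eqref{volterra}
we obtain, uniformly for $\eta\ge0$ and $|z|\to\infty$,
\[
a_\pm=1+O(|z|^{-1}),\qquad b_+=\frac u{2iz}+O(|z|^{-2}),\qquad
b_-=-\frac{\nu\bar u}{2iz}+O(|z|^{-2}),
\]
together with the $\tau$ derivatives of these relations. Consequently
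$\Omega_{12}=w(t,x)/(2iz)+O(|z|^{-2})$ in both half-planes. We integrate
\eqref{var} over a large circle. The entire function $E$ drops out, and
\[
\pi w(t,x)=\lim_{R\to\infty}\int\big(I_1w_0-\nu I_2\bar w_0\big)\,dy,\qquad
I_j=\oint_{|z|=R}T_{1j}G^+_{1j}\,dz.
\]

By \eqref{jost} and the above expansions, $M(P)$, $M(Q)$ and $a^{-1}$ are
bounded by an absolute constant in the set
$\{\eta\ge2\}\cup\{|\lambda|\ge R_1,\ \eta\ge0\}$, for some large $R_1$.
Within this set we deform the upper semicircle into a path with two parts. The
first goes vertically up from $R$ until it meets the ray
$\xi+2i+(1+i)\R_+$, and follows this ray to $\xi+2i$. The second leaves
$\xi+2i$ along the ray $\xi+2i+(-1+i)\R_+$, and then goes vertically down to
$-R$. On the first part we use the first expression in \eqref{two}, and on
the second part the second expression.

The terms $X^+$, respectively $X^-$, are then bounded by
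$Ce^{-8t|\lambda-\xi|\eta}$. They contribute $O(t^{-1/2})$ on the rays, and
$o(1)$ on the vertical segments as $R\to\infty$. The term $Z=O(|z|^{-2})$
also contributes $o(1)$ on the vertical segments. On the rays, the second
bound in \eqref{jost} and the boundedness of the Laplace transform on
$L^2(\R_+)$ show that $b_\pm(P)$ and $b_\pm(Q)$ are bounded in $L^2(d\eta)$.
By \eqref{Z} the contribution of $Z$ there is $O(1)$. What is left is the
integral of $F$ from $\xi+2i$ to $-R$.

The lower semicircle is treated by reflection, and leaves the integral of $F$
from $-R$ to $\xi-2i$. Since $F$ is entire,
\[
I_j=\int_{\xi+2i}^{\xi-2i}F\,dz+O(1+t^{-\frac12})+o(1),
\]
uniformly for $y$ in the support of $w_0$.
\end{proof}

\section{The choice of the contour}\label{s:contour}

In this section we prove Proposition~\ref{p:disp}. We need the following
consequence of Beurling's projection theorem, see
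\cite[Section III.9]{GM}. Let $\varphi$ be subharmonic near the closed disc
with center $q$ and radius $\rho$. Suppose that $\varphi\le D$ in the disc,
where $D\ge0$, and that $\varphi\le0$ on a curve joining $q$ to the boundary.
Then
\begin{equation}\label{beurling}
\varphi(z)\le\frac4\pi D\Big(\frac{|z-q|}\rho\Big)^{\frac12}
\qquad\text{in the disc.}
\end{equation}
This allows us to cross the real axis, where the bound for $\Pi$ breaks down.

\begin{lemma}\label{l:cross}
Let $D\ge2$, $\rho>0$, $\eta_0=\rho D^{-2}$ and $H\ge\eta_0$. Let $\Gamma$ be
a path in $\{\eta\ge\eta_0\}$ from $q'$ to $q$, where $\im q=\eta_0$ and
$|q'-q|\ge\rho$. Assume that $|T|\le H/\eta$ on $\Gamma$, and that $T$ is
holomorphic with $\log|T|\le D$ for $|z-q|\le\rho$. Then
\[
\int_{\Gamma\cup[q,\bar q]\cup\bar\Gamma}|T|^2\,|dz|\lesssim
H^2\Big(\eta_0^{-1}+\int_\Gamma\eta^{-2}\,|dz|\Big).
\]
\end{lemma}

\begin{proof}
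Apply \eqref{beurling} to $\varphi=\log|T|-\log(H/\eta_0)$. On $[q,\bar q]$
we have $|z-q|\le2\rho D^{-2}$, so $|T|\lesssim H/\eta_0$ there. On
$\bar\Gamma$ we use $|T(\bar z)|=|T(z)|$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:disp}]
By density we may take $w_0\in C_0^\infty$. In view of Lemma~\ref{l:kernel}
it suffices to find a path from $\xi+2i$ to $\xi-2i$ along which
\begin{equation}\label{goal}
\int|T|^2\,|dz|\lesssim K(t).
\end{equation}

By \eqref{jost} we have $\alpha(i\Lambda)\lesssim\Lambda^{-1}$ for
$\Lambda\ge2$. Multiplying \eqref{poisson} by $\Lambda$ and letting
$\Lambda\to\infty$ gives
\begin{equation}\label{aline}
\int_\R\alpha(\lambda+i\eta)\,d\lambda\lesssim1,\qquad\eta\ne0.
\end{equation}
Hence the mean of $\alpha$ over any disc of radius $\rho$ is $O(\rho^{-1})$.
If $\nu=1$, then $|f_\pm|\le|b_\pm|\le e^{1/4}8^{-1/2}<\frac12$ on the line
$\eta=2$. So Lemma~\ref{l:green} applies with $\Lambda=2$ and every
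$\lambda_0$. Together with \eqref{foc} and \eqref{Tcrude} this shows that,
for both signs,
\begin{equation}\label{logT}
\log|T(z)|\le4t|\lambda-\xi||\eta|+\alpha(z)+\log(1+|\eta|^{-1})+C.
\end{equation}
The left hand side is subharmonic in $\C$. All our bounds are uniform with
respect to real translations of $z$, so we shift the variable and assume that
$\xi=0$.

If $t\le4$, we average \eqref{logT} over unit discs. This shows that $T$ is
bounded on $[-2i,2i]$, and \eqref{goal} follows. From now on $t\ge4$.

\medskip
{\bf Case 1: $\nu=-1$.} We claim that $\log|T|\lesssim t^{1/3}$ on
$[-2i,2i]$. By symmetry it is enough to consider $z=i\eta$ with $\eta\ge0$.
Let $r_0=t^{-1/3}$. If $\eta\le2r_0$, we average \eqref{logT} over the disc
of radius $r_0$ about $i\eta$, and obtain the bound
$C(tr_0^2+r_0^{-1})\lesssim t^{1/3}$.

If $2r_0\le\eta\le2$, we average over the circle of radius $r_0^2/\eta$
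instead. The first term in \eqref{logT} is again $O(tr_0^2)$, and the third
is $O(\log t)$. Let $\bar\alpha(r)$ be the mean of $\alpha$ over the circle
$|z-i\eta|=r$. For $r<\eta$ it is nonnegative, nonincreasing, and concave in
$\log r$. By monotonicity and \eqref{aline},
$\bar\alpha(\eta/2)\lesssim\eta^{-1}$. Concavity and positivity then give
\[
\bar\alpha(r_0^2/\eta)\le\frac{\log(\eta^2/r_0^2)}{\log2}\,\bar\alpha(\eta/2)
\lesssim\frac1\eta\log\frac\eta{r_0}\lesssim\frac1{r_0}.
\]
This proves the claim, and with it \eqref{goal}.

\medskip
{\bf Case 2: $\nu=1$.} Here $h=4t\lambda\eta+p_1-p_0$. By \eqref{Th} and
Lemma~\ref{l:green},
\begin{equation}\label{Tlevel}
|T|\lesssim\eta^{-1}\qquad\text{if }|h|\le3,\ 0<\eta\le2.
\end{equation}
By \eqref{jost} we have $0\le p_0,p_1\le1/(2\eta)$. Hence $p=p_0+p_1$ is the
Poisson integral of a positive measure of mass at most $\pi$, and
$\int p\,d\lambda\le\pi$ on each horizontal line. By the weak type bound for
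the maximal function, there are $\lambda_-\in[-C_0,-1]$ and
$\lambda_+\in[1,C_0]$ such that
\begin{equation}\label{sides}
p(\lambda_\pm+i\eta)\le1\qquad\text{for all }\eta>0.
\end{equation}
Here $C_0$ is an absolute constant.

Let $\rho=t^{-1/2}$. Averaging \eqref{logT} over discs of radius $\rho$ gives
\[
\log|T|\le D:=Ct^{\frac12}\qquad\text{for }|\lambda|\le C_0+1,\ |\eta|\le2\rho.
\]
Set $\eta_0=\rho D^{-2}\sim t^{-3/2}$, and consider the rectangle
\[
\mathcal R=\{\lambda_-\le\lambda\le\lambda_+,\ \eta_0\le\eta\le2\}.
\]

We first select a level set of $h$. Where $0<h<1$ we have
$4t|\lambda|\eta\le1+p$, and therefore, by \eqref{harnack},
\[
|\nabla h|\le4t|\lambda|+4t\eta+\frac p\eta\le\frac{1+2p}\eta+4t\eta.
\]
The coarea formula gives
\[
\int_0^1\int_{\mathcal R\cap\{h=c\}}\eta^{-2}\,|dz|\,dc
\le\iint_{\mathcal R}\Big(\frac{1+2p}{\eta^3}+\frac{4t}\eta\Big)
d\lambda\,d\eta\lesssim t^3.
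\]
By Sard's theorem we can choose $c\in(0,1)$ so that the inner integral is
$O(t^3)$, $c$ is a regular value of $h$ and of its restrictions to the sides,
and $h\neq c$ at the corners. Then $\mathcal R\cap\{h=c\}$ is a compact
one-dimensional manifold whose boundary is its intersection with
$\partial\mathcal R$.

On the top side $|p_1-p_0|\le\frac14$ and
$\partial_\lambda h\ge8t-\frac14$. So there is exactly one point on the top
side at which $h=c$, and $|h|\le1$ between this point and $2i$. We start at
$2i$, move horizontally to that point, and follow the level curve to its
other end. This end lies on the bottom side or on a vertical side. In the
latter case \eqref{sides} shows that $4t|\lambda_\pm|\eta\le2$ at the end
point. Then $|h|\le3$ on the part of the side below it, and we continue
straight down.

We have constructed a path $\Gamma$ in $\mathcal R$, from $2i$ to the bottom
side, with
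\[
|h|\le3\ \text{ on }\Gamma,\qquad\int_\Gamma\eta^{-2}\,|dz|\lesssim t^3.
\]
By \eqref{Tlevel} we can apply Lemma~\ref{l:cross} with $H\sim1$. This gives
\eqref{goal}.
\end{proof}

\section{The lower bounds}\label{s:lower}

In the defocusing case we use the solution of \eqref{lin} generated by
scaling.

\begin{lemma}\label{l:lower}
If $\nu=1$ and $t\ge1$, then $L(t)\gtrsim t^{1/3}$.
\end{lemma}

\begin{proof}
Fix a real Schwartz function $\chi$ with $\|\chi\|_{L^2}=\frac12$. Let
$\ell=t^{2/3}$ and $u_0=\ell^{-1/2}\chi(x/\ell)$. The function
$w=u+xu_x+2tu_t$ solves \eqref{lin}, and $\|w(0)\|_{L^2}\lesssim1$. Hence
$\|w(t)\|_{L^2}\lesssim L(t)$.

Let $V=\int|u|^4dx$, and let $\mathcal E=\|u_x\|_{L^2}^2+V\lesssim\ell^{-1}$
be the conserved energy. The equation and the virial identity give
\[
\im\int\bar uu_t\,dx=-\mathcal E-V,\qquad
\frac d{dt}\im\int x\bar uu_x\,dx=2\mathcal E-V.
\]
Since $u_0$ is real, it follows that
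\[
\im\int\bar u(t)w(t)\,dx=-2tV(t)-\int_0^tV(t')\,dt'.
\]
Thus $\|w(t)\|_{L^2}\gtrsim tV(t)$. On the other hand
$\frac d{dt}\|xu\|_{L^2}\le2\|u_x\|_{L^2}\lesssim\ell^{-1/2}$, so that
$\|xu(t)\|_{L^2}\lesssim\ell$. Half of the mass of $u(t)$ therefore lies in
an interval of length $O(\ell)$, and $V(t)\gtrsim\ell^{-1}$. We obtain
$\|w(t)\|_{L^2}\gtrsim t/\ell=t^{1/3}$.
\end{proof}

In the focusing case we use two classical facts; see \cite{ZS,FT,KTm} for
the first and \cite{MS,KTm} for the second.

\begin{itemize}
\item[(i)] Given distinct numbers $\eta_1,\dots,\eta_N>0$, there is a
Schwartz solution $u$, an $N$-soliton, such that
\[
a(z)=\prod_{j=1}^N\frac{z-i\eta_j}{z+i\eta_j},\qquad
\psi_-=\psi_+\ \text{ at }z=i\eta_j,\quad j=1,\dots,N.
\]
Its mass is $4\sum\eta_j$, and its energy $\int|u_x|^2-|u|^4\,dx$ is
$-\frac{16}3\sum\eta_j^3$.
\item[(ii)] If $u$ is a smooth solution and $\phi\ne0$ solves \eqref{lax} at
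$z=i$, then the B\"acklund transform $u+4k$, where
$k=\phi_1\bar\phi_2/|\phi|^2$, is also a solution.
\end{itemize}

\begin{proof}[Proof of Proposition~\ref{p:pair}]
Take $u$ as in (i), with $\eta_1=1$ and all $\eta_j\in[0.99,1]$. Its energy
is negative, so
$\|u_x\|_{L^2}^2\le\|u\|_{L^4}^4\le\|u\|_{L^2}^3\|u_x\|_{L^2}$. Hence
$\|u\|_{H^1}\lesssim N^{3/2}$ at all times. Let $\psi=\psi_-=\psi_+$ be the
eigenfunction at $z=i$. We show that it is of unit size at the origin, and
exponentially small everywhere at time $t=N/7$.

At the point $(0,0)$ the vector $m_--m_+$ is bounded by $2$ and vanishes at
the zeros of the Blaschke product $a$. Hence $|m_--m_+|\le2|a|$. Since
$\det(m_--m_+,m_+)=a$, we have $|m_+|\ge\frac12$ for all $z$. In particular
\begin{equation}\label{psi0}
|\psi(0,0)|\ge\tfrac12.
\end{equation}

At the point $(t,0)$ consider $g(z)=m_--e^{4itz^2}m_+$. It vanishes at each
$i\eta_j$, and $|g|\le2e^{6t}$ for $|z-i|\le\frac12$. Dividing by
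$\prod(z-i\eta_j)$ and using the maximum principle, we find
\[
|g(z)|\le2e^{6t}3^{-N}\le2e^{-t},\qquad|z-i|\le\tfrac18.
\]
On the third of the circle $|z-i|=\frac18$ where $\lambda\ge\frac1{16}$ we
have $|e^{4itz^2}|\le e^{-t/3}$, and so $|m_-|\le3e^{-t/3}$. In the same way
$|m_+|\le3e^{-t/3}$ on the third where $\lambda\le-\frac1{16}$. The functions
$\log|m_\pm|$ are nonpositive and subharmonic, therefore
$|m_\pm(t,0,i)|\lesssim e^{-t/9}$. By \eqref{foc} this bound persists for
$m_-$ when $x\ge0$ and for $m_+$ when $x\le0$. Since
$|\psi|=e^x|m_-|=e^{-x}|m_+|$, we conclude that
\begin{equation}\label{psit}
|\psi(t,x)|^2=|m_-||m_+|\lesssim\min\{e^{-t/9},e^{-2|x|}\}.
\end{equation}

By \eqref{psi0}, at least two of the four unit vectors
$2^{-1/2}(1,\zeta)^t$, $\zeta^4=1$, have a determinant with $\psi(0,0)$ of
modulus $\gtrsim1$. Let $\phi$ and $\tilde\phi$ be the solutions of
\eqref{lax} at $z=i$ which take these two values at the origin. Let $v=u+4k$
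and $\tilde v=u+4\tilde k$ be the corresponding solutions in (ii). With
$n=(|\phi_1|^2-|\phi_2|^2)/|\phi|^2\in[-1,1]$, the first equation in
\eqref{lax} gives
\[
|v|^2=|u|^2+2n_x,\qquad k_x=-n(u+2k).
\]
So $v$ has mass at most $4N+4$, and $\|k\|_{H^1}\lesssim N^{1/2}$ at all
times. The same holds for $\tilde v$. In particular $v$ and $\tilde v$ are
the unique $H^1$ solutions with their data.

At the origin $|k-\tilde k|\ge2^{-1/2}$. The inequality
$\|f\|_{L^\infty}^2\le\|f\|_{L^2}\|f_x\|_{L^2}$ now gives
$\|v(0)-\tilde v(0)\|_{L^2}\gtrsim N^{-1/2}$.

Determinants of pairs of solutions of \eqref{lax} are constant. Hence
$|\phi||\psi|\gtrsim1$ and $|\tilde\phi||\psi|\gtrsim1$ everywhere. The
numbers $k$ and $\tilde k$ are entries of the orthogonal projections onto
$\phi$ and $\tilde\phi$, and the operator norm of the difference of these
projections is the sine of the angle between the vectors. Thus
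\[
|k-\tilde k|\le\frac{|\det(\phi,\tilde\phi)|}{|\phi||\tilde\phi|}
\lesssim|\psi|^2.
\]
By \eqref{psit} we obtain $\|v(t)-\tilde v(t)\|_{L^2}\lesssim e^{-t/18}$.
\end{proof}

\section{The regularized flows}\label{s:reg}

In this section we prove Proposition~\ref{p:reg}. Constants may depend on $s$
and $s_0$. We use the conserved energies of \cite{KT18}, see also
\cite{KVZ}: for $-\frac12<s<0$ and either sign there is a functional $E_s(u)$
which is determined by the function $a$, and which satisfies
\[
\big|E_s(u)-\|u\|_{H^s}^2\big|\lesssim\|u\|_{H^s}^4
\]
when $\|u\|_{H^s}$ is small. Consequently
\begin{equation}\label{apriori}
\|u(t)\|_{H^s}\le2\|u(0)\|_{H^s}
\end{equation}
along any continuous curve in $H^1$ on which $a$ is constant, provided that
$\|u(0)\|_{H^s}$ is small.

The next lemma replaces \eqref{jost}. It is a variant of perturbative bounds
in \cite{KT18,HKV}.

\begin{lemma}\label{l:pert}
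Let $u\in L^2$ with $\|u\|_{H^s}\le4\varepsilon$, where $\varepsilon$ is
small, and let $\eta\ge\max\{1,|\lambda|\}$. Then $f_\pm$ depend smoothly on
$u\in H^s$ as elements of $H^{1+s}$, and uniformly in $z$
\begin{equation}\label{pert}
\|f_\pm\|_{H^{1+s}}\lesssim\|u\|_{H^s},\qquad
\|M-I\|_{L^\infty}\lesssim\varepsilon\eta^{-\frac12-s}.
\end{equation}
Their derivatives in a direction $w\in L^2$ satisfy
\begin{equation}\label{pertdot}
\|\dot f_\pm\|_{H^{1+s_0}}\lesssim\|w\|_{H^{s_0}},\qquad
|\dot f_\pm(x)|\lesssim\int e^{-2\eta|x-y|}|w(y)|\,dy.
\end{equation}
\end{lemma}

\begin{proof}
Consider the Riccati equations
\begin{equation}\label{ric}
(\partial_x-2iz)f_-=\nu\bar u-uf_-^2,\qquad
(\partial_x+2iz)f_+=u-\nu\bar uf_+^2.
\end{equation}
The operators $(\partial_x\mp2iz)^{-1}$ map $H^s$ to $H^{1+s}$, uniformly in
our range of $z$. The space $H^{1+s}$ is an algebra, and its elements are
multipliers of $H^s$. By the contraction principle \eqref{ric} has small
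solutions in $H^{1+s}$, which depend smoothly on $u$ with bounded derivative.
The same is true with $s_0$ in place of $s$. The functions
\[
a_-=\exp\int_{-\infty}^xuf_-\,dy,\qquad
a_+=\exp\Big(-\nu\int_x^\infty\bar uf_+\,dy\Big),\qquad b_\pm=a_\pm f_\pm
\]
solve \eqref{volterra}, so the notation is consistent. Indicator functions of
half-lines are multipliers of $H^{-s}$, since $|s|<\frac12$. Hence the two
integrals are $O(\|u\|_{H^s}^2)$, and $|M-I|\lesssim\|u\|_{H^s}$. To gain the
power of $\eta$ we replace $z$ by $z/\eta$ and $u$ by $\eta^{-1}u(x/\eta)$,
whose $H^s$ norm is at most $\eta^{-1/2-s}\|u\|_{H^s}$. Finally, linearizing
\eqref{ric} gives
\[
\dot f_-(x)=\int_{-\infty}^xe^{2iz(x-y)}\frac{a_-(y)^2}{a_-(x)^2}
(\nu\bar w-wf_-^2)(y)\,dy,
\]
and there is a similar formula for $\dot f_+$.
\end{proof}

In particular, Lemma~\ref{l:green} applies with $\lambda_0=0$ and any
$\Lambda\ge1$. Also, \eqref{poisson} at the point $2i\Lambda$ gives
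\begin{equation}\label{aline2}
\int_{-\Lambda}^\Lambda\alpha(\lambda+i\eta)\,d\lambda\lesssim\Lambda,
\qquad0<|\eta|\le\Lambda,\quad\Lambda\ge1.
\end{equation}

For $\kappa\ge16$, the flow $\Phi^\kappa_t$ is defined by
\begin{equation}\label{kflow}
u_t=-4i\kappa^2u+4i\kappa^3\big(\Pi_{12}(i\kappa)+\Pi_{12}(-i\kappa)\big).
\end{equation}
By \eqref{Pi}, \eqref{ric} and Lemma~\ref{l:pert}, the right hand side is a
smooth vector field on $\{u\in H^1:\|u\|_{H^s}<4\varepsilon\}$ with at most
linear growth in $H^1$. Using $\Pi_x=[A,\Pi]$ and
$A(z_0)-A(z)=i(z-z_0)\sigma_3$, one checks that \eqref{kflow} is the same as
\eqref{zc} with
\[
B=-2i\kappa^2\sigma_3+\kappa^3\sum_\pm\frac{2\Pi(\pm i\kappa)-I}{z\mp i\kappa}.
\]
This matrix satisfies \eqref{Bprop} with
\[
\omega(z)=\omega_\kappa(z)=\frac{2\kappa^2z^2}{z^2+\kappa^2}.
\]
By Lemma~\ref{l:T} the function $a$ is conserved. So by \eqref{apriori},
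$H^1$ data with $\|u_0\|_{H^s}<2\varepsilon$ give global solutions. The
reflection $u(x)\to u(-x)$ preserves \eqref{kflow}. Indeed, at $z=i\kappa$ it
replaces $f_\pm(x)$ by $-\nu\bar f_\mp(-x)$, and thus interchanges the last
two terms.

\begin{proof}[Proof of Proposition~\ref{p:reg} a)]
Objects associated with $u^\kappa(t)=\Phi^\kappa_tu_0$ carry a superscript
$\kappa$. The function $a$ is the same for the two solutions. Take the
transfer matrices of both flows from $(0,x)$ to $(t,x)$, and set
$\mathcal T(x,z)=T(T^\kappa)^{-1}$. It is holomorphic for $|z|<\kappa$, and
$\mathcal T^\sharp=\mathcal T$. By \eqref{TM}, with all Jost solutions taken
at time $t$,
\begin{equation}\label{calT}
\mathcal T=Me^{-i\vartheta\sigma_3}(M^\kappa)^{-1},\qquad
\vartheta=t(2z^2-\omega_\kappa)=\frac{2tz^4}{z^2+\kappa^2}.
\end{equation}
Our choice of $\kappa$ gives $|\vartheta|\lesssim\Lambda^{-2}$ for
$|z|\le8\Lambda$.

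Each term in an off-diagonal entry of \eqref{calT} contains a factor $b_\pm$
or $b^\kappa_\pm$. Therefore \eqref{bl2}, \eqref{foc} and
Lemma~\ref{l:green} imply
\[
\sup_x|\mathcal T(x,z)|+\Lambda^{\frac12}\|\mathcal T_{12}(\cdot,z)\|_{L^2}
\lesssim e^{\alpha(z)}\Lambda/|\eta|,\qquad|z|\le8\Lambda.
\]
By \eqref{aline2}, the logarithm of the right hand side has bounded mean over
discs of radius $4\Lambda$ in this region. The functions
$\log|\mathcal T(x,z)|$ and $\log\|\mathcal T_{12}(\cdot,z)\|_{L^2(-n,n)}$
are subharmonic in $z$, for each $x$ and each $n$. Hence
\[
\sup_x|\mathcal T(x,z)|+\Lambda^{\frac12}\|\mathcal T_{12}(\cdot,z)\|_{L^2}
\lesssim1,\qquad|z|\le4\Lambda.
\]
For $|z-i\Lambda|\le\Lambda/2$, \eqref{pert} and \eqref{calT} give
$|\mathcal T-I|\lesssim\Lambda^{-1/2-s}$. We apply the three circles theorem
with center $i\Lambda$ and radii $\Lambda/2$, $\Lambda$, $2\Lambda$, and
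obtain
\[
\sup_x|\mathcal T(x,i)-I|\lesssim\Lambda^{-\frac{1+2s}4}.
\]

Let $f$ and $f^\kappa$ be the functions $f_+$ at $z=i$ for $u(t)$ and
$u^\kappa(t)$. By \eqref{calT},
\[
f=\frac{\mathcal T_{11}f^\kappa+\mathcal T_{12}}
{\mathcal T_{21}f^\kappa+\mathcal T_{22}}.
\]
For large $\Lambda$ the last two estimates therefore give
$\|f-f^\kappa\|_{L^2}\lesssim\Lambda^{-(1+2s)/4}$. Interpolating with
\eqref{pert},
\[
\|f-f^\kappa\|_{H^{1+s_0}}\lesssim\Lambda^{-\beta},\qquad
\beta=\frac{(1+2s)(s-s_0)}{4(1+s)}.
\]
By \eqref{ric} we have $u=f_x-2f+\nu\bar uf^2$, and likewise for $u^\kappa$.
Subtracting,
\[
\|u-u^\kappa\|_{H^{s_0}}\lesssim\|f-f^\kappa\|_{H^{1+s_0}}
+\varepsilon^2\|u-u^\kappa\|_{H^{s_0}}.
\]
The last term can be absorbed on the left.
\end{proof}

Part b) rests on the following counterpart of Case 2 in
Section~\ref{s:contour}. The phase now has poles at $\pm i\kappa$, and the
level curves start there.

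\begin{lemma}\label{l:res}
Let $\nu=1$, and let $u$ be an $H^1$ solution of \eqref{kflow} with
$\|u\|_{L^\infty H^s}\le2\varepsilon$. Put $N=\kappa(1+t)$, and assume that
$t\ge\kappa^{-2}$ and $0\le x-y\lesssim N^2$. Then for $j=1,2$
\[
\Big|\sum_\pm\oint_{|z\mp i\kappa|=1}T_{1j}G^+_{1j}\,dz\Big|\le N^C.
\]
\end{lemma}

\begin{proof}
We first find a rectangle which confines the level curves. Let
$\Lambda=2\kappa^2(1+t)$, so that $|t\im\omega_\kappa|\le1$ for
$|z|\ge\Lambda$. By \eqref{pert}, $p=p_0+p_1$ is bounded on the ray
$i[1,\infty)$. Since $p(i\Lambda)\lesssim1$, the measure in the Poisson
representation of $p$ gives mass $O(\Lambda)$ to $[-4\Lambda,4\Lambda]$, and
the rest of the representation is $O(1)$ for $|\lambda|\le2\Lambda$,
$\eta\le\Lambda$. By the weak type maximal bound there are $\lambda_\pm$ with
$\pm\lambda_\pm\in[\Lambda,2\Lambda]$ such that
$p(\lambda_\pm+i\eta)\lesssim1$ for $0<\eta\le\Lambda$. By Harnack's
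inequality $p$ is also bounded on the segment joining
$\lambda_\pm+i\Lambda$. Finally $(x-y)\eta\ge0$, and $\omega_\kappa$ is real
on the imaginary axis. We conclude that
\begin{equation}\label{barrier}
h\ge-C_1
\end{equation}
on these three segments and on the ray $i(\kappa,\infty)$.

Next, \eqref{Tcrude}, Lemma~\ref{l:green} and \eqref{aline2} give, after
averaging over unit discs,
\[
\log|T|\le D:=N^C\qquad\text{for }|\lambda|\le2\Lambda+1,\ |\eta|\le2.
\]
We set $\eta_0=D^{-2}$.

Near $i\kappa$ we have
\[
h=\re\frac{t\kappa^3}{z-i\kappa}+h_0,
\]
where $t\kappa^3\ge1$, and $h_0$ is harmonic and bounded by $N^C$ for
$|z-i\kappa|\le1$. Take $r=N^{-C'}$ with $C'$ large, and let
$c\in(-C_1-2,-C_1-1)$. Then the circle $|z-i\kappa|=r$ meets $\{h=c\}$
transversally at exactly two points $q_1,q_2$. We label them so that $h\le c$
on the counterclockwise arc from $q_1$ to $q_2$. Let
\[
\mathcal R=\{\lambda_-\le\lambda\le\lambda_+,\ \eta_0\le\eta\le\Lambda,\
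|z-i\kappa|\ge r\}.
\]
By \eqref{harnack}, $|\nabla h|\le N^C$ in $\mathcal R$. Using the coarea
formula and Sard's theorem, we choose $c$ so that $\mathcal R\cap\{h=c\}$ has
length at most $N^C$ and is a compact one-dimensional manifold transverse to
$\partial\mathcal R$. On this set $|T|\lesssim\Lambda/\eta$, by \eqref{Th}
and Lemma~\ref{l:green}.

We now shrink the two circles in the statement to radius $r$. The term $Z$ is
bounded on them. By \eqref{Th}, $X^-$ is bounded on the arc where $h\le c$,
and $X^+$ is bounded on the complementary arc. The same is true on the
reflected arcs. Let $\mathbf F$ be a primitive of $F$ in the simply connected
domain obtained by removing the rays $\pm i[\kappa,\infty)$ from $\C$. By
\eqref{barrier}, the set $\{h\le c\}$ and its reflection lie in this domain.
So \eqref{two} shows that the sum of the two integrals equals
\begin{equation}\label{four}
\mathbf F(q_2)-\mathbf F(q_1)+\mathbf F(\bar q_1)-\mathbf F(\bar q_2)+O(1).
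\end{equation}

By \eqref{barrier}, the level curves which start at $q_1$ and $q_2$ cannot
end on the top or on the vertical sides of $\mathcal R$. There are two
possibilities. If $q_1$ is joined to $q_2$, we estimate \eqref{four} by
integrating $|T|^2$ along this curve and its reflection. Otherwise both
curves end on the bottom side. Then Lemma~\ref{l:cross}, with $\rho=1$ and
$H\sim\Lambda$, bounds $\mathbf F(q_1)-\mathbf F(\bar q_1)$ and
$\mathbf F(q_2)-\mathbf F(\bar q_2)$. Either way \eqref{four} is at most
$N^C$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:reg} b)]
Since the ball is convex, it suffices to bound on $H^{s_0}$ the propagator
$S(t,t')$ of the linearization of \eqref{kflow}. This has the form
\[
w_t=-4i\kappa^2w+\mathcal L(t)w,
\]
where $\mathcal L$ is a real linear integral operator. By \eqref{Pi} and
\eqref{pertdot},
\begin{equation}\label{calL}
\|\mathcal Lw\|_{L^2}\lesssim\kappa^3\|w\|_{H^{s_0}},\qquad
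|\mathcal Lw(x)|\lesssim\kappa^3\int e^{-2\kappa|x-y|}|w(y)|\,dy.
\end{equation}
The first bound and Gronwall's inequality settle the focusing case.

Let $\nu=1$. We iterate Duhamel's formula using the second bound in
\eqref{calL}. The function $\kappa^3e^{-2\kappa|x|}e^{|x|}$ is $O(\kappa^2)$
in $L^1$ and $O(\kappa^3)$ in $L^\infty$. Hence $S(t,0)-e^{-4i\kappa^2t}$ has
a real linear kernel $\mathcal K$ with
\begin{equation}\label{Kcrude}
|\mathcal K(x,y)|\lesssim\kappa\exp(C_2\kappa^2t-|x-y|).
\end{equation}
If $t\le\kappa^{-2}$, or if $|x-y|\ge2C_2\kappa^2t$, this is
$O(\kappa e^{-|x-y|/2})$.

In the remaining region we use Lemma~\ref{l:var}. Let $x$ lie to the right of
the support of $w_0\in C_0^\infty$, and choose $y_+=x$. Then $T_+$ is
obtained by solving $\psi_t=B\psi$ alone. So it is holomorphic on the Riemann
sphere away from $\pm i\kappa$, and its value at infinity does not depend on
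$u$. Thus $E$ is holomorphic and vanishes at infinity.

To find its leading coefficient we let $z\to\infty$ along the positive
imaginary axis. Since $u$ and $w$ are in $H^1$, \eqref{volterra} shows that
$M-I$ and $\dot M$ are $O(|z|^{-1})$, and that $2iz\dot b_+\to w$. Hence
$2iz\Omega_{12}\to w(t,x)$. The integral in \eqref{var} is $O(|z|^{-2})$,
because $Z=O(|z|^{-2})$ and $X^+$ decays exponentially. Therefore
$2izE_{12}\to w(t,x)$, and by the residue theorem
\[
\pi w(t,x)=\sum_\pm\oint_{|z\mp i\kappa|=1}E_{12}\,dz.
\]
Since $\Omega$ is holomorphic inside both circles, \eqref{var} turns this
into
\[
\pi w(t,x)=-\int\sum_\pm\oint_{|z\mp i\kappa|=1}
\big(T_{11}G^+_{11}w_0(y)-T_{12}G^+_{12}\bar w_0(y)\big)\,dz\,dy.
\]
By Lemma~\ref{l:res}, $|\mathcal K|\le N^C$ almost everywhere in the part of
the remaining region where $x>y$; here $N=\kappa(1+t)$. The part where $x<y$
follows by reflection.

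Together with \eqref{Kcrude} and Schur's test this gives
$\|S(t,0)\|_{L^2\to L^2}\le N^C$. By time translation the same bound holds
for $S(t,t')$, $0\le t'\le t$. Finally
\[
S(t,0)w_0=e^{-4i\kappa^2t}w_0
+\int_0^tS(t,t')\mathcal L(t')\big(e^{-4i\kappa^2t'}w_0\big)\,dt',
\]
and the first bound in \eqref{calL} yields
$\|S(t,0)\|_{H^{s_0}\to H^{s_0}}\lesssim N^C$.
\end{proof}

\section{Conclusion}

It remains to derive the results stated in the introduction. By time reversal
we consider only $t\ge0$.

\begin{proof}[Proof of Theorem~\ref{t:lip}]
The unit ball is convex, and the flow is continuous in $L^2$. So for the
upper bounds it suffices to estimate Schwartz solutions $w$ of \eqref{lin},
where $u$ is a Schwartz solution with $\|u_0\|_{L^2}\le1$. We work on the
interval $[0,t]$, $t\ge1$. Let $w^0$ be the free Schr\"odinger wave with data
$w_0$. The Strichartz estimate gives
$\|w^0\|_{L^4L^\infty}\lesssim\|w_0\|_{L^2}$. The difference $w-w^0$ solves
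\eqref{lin} with zero data and with the source term
$2\nu(2|u|^2w^0+u^2\bar w^0)$, whose $L^1_x$ norm is at most
$6\|w^0\|_{L^\infty_x}$. By Duhamel's formula, Proposition~\ref{p:disp} and
Young's inequality in time,
\[
\|w\|_{L^4L^\infty}\lesssim tK(t)\|w_0\|_{L^2}.
\]
Moreover
\[
\frac d{dt}\|w\|_{L^2}^2\le4\int|u|^2|w|^2\,dx\le4\|w\|_{L^\infty}^2.
\]
Integrating and using H\"older's inequality we obtain
$L(t)\lesssim t^{5/4}K(t)$. This gives both upper bounds.

The defocusing lower bound is Lemma~\ref{l:lower}. In the focusing case we
run the solutions of Proposition~\ref{p:pair} backwards from time $N/7$. This
shows that
\[
L(64N^3/7)\gtrsim N^{-\frac12}e^{cN}.
\]
Since $L$ is nondecreasing and at least $1$, the lower bound follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:forced}]
Let $\Phi_t$ be the NLS flow, and let $0=t_0<\dots<t_n=t$ be a sufficiently
fine partition. The Strichartz estimates give
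\[
\|v(t_{j+1})-\Phi_{t_{j+1}-t_j}v(t_j)\|_{L^2}\lesssim
\|g\|_{L^1([t_j,t_{j+1}];L^2)}.
\]
We apply $\Phi_{t-t_{j+1}}$, whose Lipschitz constant on the unit ball is at
most $L(t)$, and sum over $j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:holder}]
For $\mu\le1$ we have
$\|\mu u_0(\mu\,\cdot)\|_{H^s}\le\mu^{1/2+s}\|u_0\|_{H^s}$. So in the upper
bounds we may assume by scaling that $R_0=\varepsilon$, and by density that
the data are Schwartz functions. Proposition~\ref{p:reg} gives, for
$\Lambda\ge\Lambda_0$,
\[
\|u(t)-v(t)\|_{H^{s_0}}\lesssim\Lambda^{-\beta}+d\cdot
\begin{cases}(\Lambda(1+t))^{C},&\nu=1,\\
\exp(C\Lambda^9(1+t)^4),&\nu=-1.\end{cases}
\]
We choose $\Lambda$ so that the factor multiplying $d$ equals $d^{-1/2}$. The
first term becomes a multiple of $(1+t)^\beta d^{\beta/2C}$, respectively of
$(1+t)^{4\beta/9}(\log d^{-1})^{-\beta/9}$. If this $\Lambda$ is smaller than
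$\Lambda_0$, then the left hand side is $O(\Lambda^{-\beta})$ anyway, by
\eqref{apriori}. Since $\beta<1$, both upper bounds follow.

For the focusing lower bound we start from Proposition~\ref{p:pair}. We
reverse time, and rescale so that the interval of length $N/7$ becomes
$[0,1]$. For large $N$ this gives solutions $u$ and $v$, with $H^1$ norms at
most $N^C$, such that
\[
\|u_0-v_0\|_{L^2}\le e^{-cN},\qquad\|u(1)-v(1)\|_{L^2}\ge N^{-C}.
\]
By interpolation $\|u(1)-v(1)\|_{H^{-1}}\ge N^{-C}$, with a larger $C$. Now
we apply a Galilean transformation with parameter $k\ge1$, using
\[
\|e^{ikx}f\|_{H^s}\lesssim k^s\|f\|_{H^1},\qquad
\|e^{ikx}f\|_{H^{s_0}}\gtrsim k^{s_0}\|f\|_{H^{-1}}.
\]
Since $s<0$, taking $k$ to be a large power of $N$ puts both data in the ball
of radius $R_0$ in $H^s$. We still have $d\le e^{-cN}$, while the distance in
$H^{s_0}$ at time $1$ is at least a negative power of $N$. This completes the
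proof.
\end{proof}

\end{document}
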